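# Higher $\mathscr L$-invariants in semistable representations of $\mathrm{GL}_n(\mathbf Q_p)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\rho_p$ be a generic non-critical semistable representation of $\mathrm{Gal}_{\mathbf Q_p}$ of dimension $n$, with regular Hodge–Tate weights and monodromy operator $N$. We attach to $\rho_p$ a finite length locally analytic representation of $\mathrm{GL}_n(\mathbf Q_p)$ and prove, under the Taylor–Wiles hypotheses, that it embeds in the Hecke eigenspace of completed cohomology. It determines $\rho_p$ whenever $N^3=0$, in every dimension and for all weights. For arbitrary $N$ it determines the Hodge filtration up to an explicit unipotent group; we do not remove this ambiguity. The main new point is to realize the non-trianguline deformations of a rank two Steinberg subquotient on the automorphic side, by interpolation from crystalline points. Neither ordinarity nor the $p$-adic Langlands correspondence for $\mathrm{GL}_2(\mathbf Q_p)$ is used.

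## 1. Introduction

Our purpose is to find higher $\mathscr L$-invariants of semistable Galois representations inside completed cohomology, in arbitrary rank and weight.

Let $p>2$, let $E/\mathbf Q_p$ be a large finite extension, and put $G=\mathrm{GL}_n(\mathbf Q_p)$. Let $\rho_p$ be semistable with Hodge–Tate weights $h_1>\dots>h_n$, and put $\mathbf D=D_{\rm rig}(\rho_p)$ and $D=D_{\rm st}(\rho_p)$. We assume that $\mathbf D$ is *generic*. This means that $D$ has a basis $e_{r,a}$ ($1\le r\le s$, $1\le a\le l_r$) with
$$\varphi e_{r,a}=\alpha_rp^{a-1}e_{r,a},\qquad Ne_{r,a}=e_{r,a-1},\qquad e_{r,0}=0,$$
and that eigenvalues from two different *segments* $r$ never have ratio $1$ or $p$. We also assume that $\mathbf D$ is *non-critical*: every $(\varphi,N)$-stable subspace is in general position with the Hodge filtration.

The locally algebraic representation $\pi^{\rm alg}$ attached to $\rho_p$ ignores the Hodge filtration. One looks for a larger representation which depends only on $\rho_p$, determines it, and occurs in completed cohomology. The following cases are known.

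1. ($N=0$.) This is due to Ding [Di2]. Breuil–Ding [BD2] remove the non-criticality assumption.
2. ($N^2=0$.) This is due to He [He]. For longer segments, the representation that He embeds globally sees only the *simple* $\mathscr L$-invariants [Di1] of the Steinberg subquotients. The higher ones are encoded there in Qian's Ext groups [Qi], without a local-global statement.
3. ($n=3$, $N^2\ne0$, weights $(2,1,0)$.) This is due to Breuil–Ding [BD1], following [Br2]. Their proof uses ordinary parts and the $p$-adic Langlands correspondence for $\mathrm{GL}_2(\mathbf Q_p)$.

### 1.1 Galois side

Let $F^k\subset D$ be the step of the Hodge filtration of codimension $k$. The stable subspaces $D_I=\langle e_{r,a}:a\le a_r\rangle$ are indexed by tuples $I=(a_1,\dots,a_s)$ with $0\le a_r\le l_r$. Non-criticality says that $D=D_I\oplus F^{|I|}$. Let $\mathrm{pr}_I$ be the resulting projector onto $D_I$. A subquotient is *Steinberg* if it has a single segment.

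Let $U_k\subset\mathrm{GL}(D)$ be the group of $g$ such that $ge_{r,a}-e_{r,a}\in\langle e_{r,b}:b\le a-k\rangle$ for all $r,a$. Then $U_3$ has dimension $\sum_{l_r\ge4}\binom{l_r-2}{2}$, and it is trivial exactly when $N^3=0$. Write $\mathbf D'\sim\mathbf D$ if $\mathbf D'$ is isomorphic to the module obtained by moving the Hodge filtration of $D$ by an element of $U_3$.

**Theorem 1.1.** *Let $\mathbf D,\mathbf D'$ be generic and non-critical, with the same weights and the same $(\varphi,N)$-module. Assume that:*

*(a) corresponding Steinberg subquotients of rank $2$ and $3$ are isomorphic;*

*(b) every linear relation among the $\mathrm{pr}'_I$ also holds among the $\mathrm{pr}_I$.*

*Then $\mathbf D'\sim\mathbf D$.*

### 1.2 Automorphic side

In §6 we attach to $\mathbf D$, by a local construction, an admissible locally analytic representation $\pi(\mathbf D)$. It has finite length and socle $\pi^{\rm alg}$, and its constituents come from principal series. Let $\Pi_x$ be the eigenspace of a patched representation at a point $x$ above $\rho_p$ satisfying Hypothesis 7.1. Under the Taylor–Wiles hypotheses, Hecke eigenspaces in the completed cohomology of definite unitary groups are of this form.

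**Theorem 1.2.** *(1) Every embedding $\pi^{\rm alg}\hookrightarrow\Pi_x$ extends to an embedding $\pi(\mathbf D)\hookrightarrow\Pi_x$.*

*(2) If $\mathbf D'$ is generic, non-critical and semistable, and $\pi(\mathbf D')$ embeds in $\Pi_x$, then $\mathbf D'\sim\mathbf D$.*

*In particular, if $N^3=0$, then $\pi(\mathbf D')$ embeds in $\Pi_x$ if and only if $\mathbf D'\cong\mathbf D$.*

Thus $\pi(\mathbf D)$ determines $\rho_p$ for every monodromy type in dimension $3$, and for every type except the Steinberg one in dimension $4$. **The general problem is not solved here.** When $N^3\neq0$, the $\dim U_3$ remaining parameters are not recovered.

As in [BD1], a higher $\mathscr L$-invariant is read off from the non-trianguline deformations of a rank two Steinberg subquotient $\mathbf S$. These are not tangent to the eigenvariety, and the difficulty is to see them automorphically. We do this in Theorem 7.5, as follows.

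Move $\mathbf S$ in a trianguline family with weight parameter $\kappa$. At nearby crystalline points, every deformation is a sum of trianguline deformations for the two refinements, so it is understood. We construct an extension of principal series over the whole family which interpolates these deformations, and compute its normalization at crystalline points on both sides. The ratio has exactly a simple pole at $\kappa=0$. A change of lattice absorbs this pole, and specializing gives the required representation.

Several ideas are borrowed. The passage from relations among deformations to subrepresentations is Ding's [Di2]. The use of all Steinberg subquotients is He's [He], and the minors in §3 are those of Fock–Goncharov [FG]. Dividing by $\kappa$ goes back to Greenberg–Stevens [GS]; see [GR] for families of principal series. The extension $Y(\delta)$ of §5, and complexes of the kind used there, appear in [Co] and [GRJ]. Embeddings like those of Proposition 7.4 appear in [BC] and [BH].

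## 2. Preliminaries

### 2.1 General notation

Let $B$, $\overline B$, $T$ be the upper Borel subgroup, the lower Borel subgroup and the diagonal torus of $G$. Let $N_0$ be the group of integral upper unipotent matrices. We write $z$ for the identity character of $\mathbf Q_p^\times$ and $\mathrm{unr}(\alpha)$ for the unramified character $p\mapsto\alpha$. The cyclotomic character is $\chi=z\,\mathrm{unr}(p^{-1})$, of weight $1$. We take $\log p=0$. The *weight* of $a\log+b\,\mathrm{val}$ is $a$. Throughout, $\epsilon^2=0$.

For an affinoid algebra $A$ and a character $\delta:T\to A^\times$, put
$$\mathrm{PS}(\delta)=\big(\mathrm{Ind}_{\overline B}^G\,\delta_1\otimes\delta_2\chi\otimes\dots\otimes\delta_n\chi^{n-1}\big)^{\rm an}.$$
A *family* of representations is an iterated extension of such modules which is split as a topological $A$-module. For $\psi\in\mathrm{Hom}(T,A)$, let $\zeta(\psi)$ be the self-extension $\mathrm{PS}(\delta(1+\epsilon\psi))$ of $\mathrm{PS}(\delta)$. We keep the same name for its pull-backs and push-forwards.

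Let $\mathbf 1\in\mathrm{PS}(\delta)$ be the function supported on $\overline BN_0$ and equal to $1$ on $N_0$. It is an eigenvector in Emerton's Jacquet module. If $\delta_j=\mathrm{unr}(\phi_j)z^{h_j}$ with $h_1>\dots>h_n$, it generates the locally algebraic subrepresentation $\mathrm{PS}^{\rm alg}(\delta)$.

For a representation $V$ of $\mathrm{GL}_2(\mathbf Q_p)$, let $\mathrm{Ind}_iV$ be the locally analytic parabolic induction of $V\otimes\chi^{i-1}\circ\det$, placed in positions $i,i+1$, and of the characters $\delta_j\chi^{j-1}$ for $j\ne i,i+1$. Thus $\mathrm{Ind}_i\mathrm{PS}(\delta_i,\delta_{i+1})=\mathrm{PS}(\delta)$.

### 2.2 Semistable $(\varphi,\Gamma)$-modules

A *refinement* $u$ is a maximal chain of subspaces $D_I$. If it is non-critical and orders the eigenvalues as $\phi_1,\dots,\phi_n$, it gives a triangulation of $\mathbf D$ with parameter $\delta_{u,j}=\mathrm{unr}(\phi_j)z^{h_j}$. Let $S_0(u)$ be the set of $i$ such that the subquotient in positions $i,i+1$ is Steinberg.

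Any two refinements are joined by exchanges of adjacent eigenvalues from different segments. By genericity, all $\mathrm{PS}^{\rm alg}(\delta_u)$ are therefore isomorphic, and we identify them with one representation $P$. Its generic constituent $\pi^{\rm alg}$ is a quotient. Put $P_0=\ker(P\to\pi^{\rm alg})$.

By [OS], $\pi^{\rm alg}$ occurs once in $\mathrm{PS}(\delta_u)$, and it does not occur in a principal series of non-dominant weight.

For the cohomology of $(\varphi,\Gamma)$-modules over the Robba ring $\mathcal R_A$, we use freely the finiteness, base change and duality theorems of [KPX].

## 3. Reinterpretation of the Hodge parameters

*Proof of Theorem 1.1.* Choose linear forms $\xi^1,\dots,\xi^n$ with $F^k=\bigcap_{j\le k}\ker\xi^j$. Let $p_I\neq0$ be the determinant of $\xi^1,\dots,\xi^{|I|}$ on the basis of $D_I$. Define $p'_I$ in the same way and put $q_I=p'_I/p_I$. Write $J+r$ for the tuple obtained from $J$ by increasing $a_r$ by one.

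*Step 1: for $r\ne r'$, the ratio $q_{J+r}/q_{J+r'}$ is independent of $J$.* It suffices to compare $J$ with $J+r''$. Put $J'=J+r+r'+r''$. The subquotient $D_{J'}/D_J$ is the middle summand in
$$D=D_J\oplus(D_{J'}\cap F^{|J|})\oplus F^{|J'|}.$$
Its projectors are the $\mathrm{pr}_I-\mathrm{pr}_J$, and its minors are the $\pm p_I/p_J$. So we may assume $n=3$ and $J=0$. Write $\xi=\xi^1$, and write $p_i$, $p_{ij}$ for the minors in a basis $e_1,e_2,e_3$.

Suppose $r''=r$ (the case $r''=r'$ is symmetric), so that $Ne_2=e_1$. The $\mathscr L$-invariants of the Steinberg submodule and the Steinberg quotient are $p_2/p_1$ and $p_{23}/p_{13}$. Since $p_1p_{23}-p_2p_{13}+p_3p_{12}=0$, their difference is $p_3p_{12}/p_1p_{13}$. So (a) gives $q_{12}/q_{13}=q_1/q_3$.

Suppose $r,r',r''$ are distinct. The vector $v=(p_{23},-p_{13},p_{12})$ spans $F^2$, and
$$\mathrm{pr}_i+\mathrm{pr}_{jk}-1=\frac{e_i\otimes\xi}{p_i}-\frac{v\otimes e_i^*}{v_i}.$$
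These three operators satisfy the linear relation with coefficients $p_iv_i$. The off-diagonal entries show that it is the only relation, up to a scalar. By (b), $q_iq_{jk}$ is independent of $i$, as required.

*Step 2.* Step 1 gives $q_I=c_{|I|}\prod_rz_r^{a_r}$ for suitable constants. After rescaling the $\xi'^j$ and the segments, we have $p'_I=p_I$ for all $I$. We show by induction on $n$ that $\xi'=\xi g$ for some $g\in U_1$, after adding to each $\xi'^j$ a combination of the previous ones.

Let $e=e_{s,l_s}$, and let $H$ be the span of the other basis vectors. By induction we may assume that $\xi'^j=\xi^j$ on $H$ for all $j$. Then $\xi'=\xi g$, where $g$ is the identity on $H$.

Take a maximal chain of subspaces $D_J$ from $\langle e_{s,a}:a<l_s\rangle$ to $H$. For each of them, the linear form $w\mapsto(\xi^1\wedge\dots\wedge\xi^{|J|+1})(D_J,w)$ kills $ge-e$, because $p'_{J+s}=p_{J+s}$. By non-criticality, its kernel on the next member of the chain (on $D$, if $D_J=H$) is $D_J$. Descending the chain gives $ge-e\in\langle e_{s,a}:a<l_s\rangle$, so $g\in U_1$.

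*Step 3.* On each segment, viewed as a submodule, the two Hodge filtrations are given by upper unipotent matrices $L$ and $L'=g^{-1}L$. By (a), these agree on the first two superdiagonals. Hence $g\in U_3$. ∎

## 4. Deformations of semistable $(\varphi,\Gamma)$-modules

In this section $\mathbf D$ is generic and $u$ is a non-critical refinement. Let $\mathrm{End}_u(\mathbf D)$ be the module of endomorphisms preserving the triangulation. Put $\mathrm{Ext}^1_u(\mathbf D)=H^1(\mathrm{End}_u\mathbf D)$. A class $\tau$ in this space has a parameter $\psi(\tau)\in\mathrm{Hom}(T,E)$.

**Lemma 4.1.** $H^2(\mathrm{End}_u\mathbf D)=0$.

*Proof.* By duality it suffices to consider $f\in\mathrm{End}(D)$ with $\varphi f\varphi^{-1}=pf$ such that $[N,f]$ is strictly upper triangular for $u$, and to show that $f=0$. Genericity gives $fe_{r,a}=c_{r,a}e_{r,a+1}$. Then $[N,f]$ is diagonal with entries $c_{r,a}-c_{r,a-1}$, so $f=0$. ∎

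**Lemma 4.2.** *Let $A$ be an affinoid algebra with a rational point. Suppose given deformations over $A$ of the subquotient of $\mathbf D$ between two steps of $u$, and of all the remaining $\delta_{u,j}$. After shrinking $A$, and changing the latter deformations by unramified characters, these are the graded pieces of a deformation of $\mathbf D$.*

*Proof.* We add one character at a time. By duality it suffices to lift an extension $c$ of $\mathcal R(\delta_j)$ by a module $\mathbf D_0$ which is already deformed. Here $H^0(\mathbf D_0(\delta_j^{-1}))=0$. The group $H^2(\mathbf D_0(\delta_j^{-1}))$ has dimension at most one, and it vanishes unless $N$ sends the new basis vector to a non-zero vector of $D_{\rm st}(\mathbf D_0)$. If it vanishes, $c$ lifts.

Otherwise $c\cup\mathrm{val}\ne0$. If not, there would be a deformation with $\mathbf D_0$ constant and quotient $\delta_j(1+\epsilon\,\mathrm{val})$. It would be semistable, because the weights decrease, and this contradicts $N\varphi=p\varphi N$.

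Now twist the deformation of $\delta_j$ by $\mathrm{unr}(1+w)$, for a new variable $w$. Locally, cohomology is computed by a map from a free module in degree $1$ to a free module of rank one in degree $2$. The image of a lift of $c$ is a function whose $w$-derivative at the given point is non-zero. Solve for $w$ by the implicit function theorem. ∎

In particular,
$$\mathrm{Hom}(T,E)=\psi(\mathrm{Ext}^1_u(\mathbf D))+\mathrm{Hom}_{\rm sm}(T,E).\tag{4.1}$$
Twisting the segments shows that $\psi(\mathrm{Ext}^1_u(\mathbf D))$ contains every smooth $\psi$ which is *constant on segments*. So $\psi$ is surjective if $\mathbf D$ is crystalline.

Let $\nu=\exp^*:H^1(\mathrm{End}\,\mathbf D)\to\mathrm{End}(D)$. Up to sign this is Fontaine's nilpotent operator; see [BHS2, §3] and [BD2, §2.4]. Its image preserves the Hodge filtration. Its kernel consists of the de Rham deformations, which are trianguline for every refinement. If $\tau\in\mathrm{Ext}^1_u(\mathbf D)$ and $u=(D_{I_j})_j$, then $\nu(\tau)$ also preserves $u$, and hence
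$$\nu(\tau)=\pm\sum_j\mathrm{wt}(\psi_j(\tau))\,(\mathrm{pr}_{I_j}-\mathrm{pr}_{I_{j-1}}).\tag{4.2}$$

Let $\mathbf S$ be non-critical Steinberg of rank two, with parameter $(\delta_1,\delta_2)$. Cup product pairs the planes $H^1(\mathcal R(\delta_1/\delta_2))$ and $\mathrm{Hom}(\mathbf Q_p^\times,E)$ perfectly [Di1]. The line $\mathscr L(\mathbf S)\ne E\,\mathrm{val}$ orthogonal to the class of $\mathbf S$ determines $\mathbf S$. If $\mathbf S$ is the subquotient of $\mathbf D$ in positions $i,i+1$, then by Lemma 4.2
$$\mathscr L(\mathbf S)=\{\psi_i(\tau)-\psi_{i+1}(\tau):\tau\in\mathrm{Ext}^1_u(\mathbf D)\}.\tag{4.3}$$

The next lemma is the definition of higher $\mathscr L$-invariants in [BD1].

**Lemma 4.3.** *Let $\mathbf S_3$ be non-critical Steinberg of rank three, given by $c\in H^1(\mathbf S(\delta_3^{-1}))$. Then $\mathbf S_3$ is determined by $\mathbf S$, $\delta_3$ and the kernel of*
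$$\omega=c\cup-:\ H^1(\mathrm{End}\,\mathbf S)\to H^2(\mathbf S(\delta_3^{-1}))\cong E.$$
*We have $\omega(\mathrm{val})\neq0$. If $\mathbf S_3$ has a deformation with graded pieces $\tau$ and $\delta_3(1+\epsilon\psi_3)$, then $\omega(\tau-\psi_3)=0$.*

*Proof.* The last assertion describes the usual obstruction, and $\omega(\mathrm{val})\ne0$ was shown in Lemma 4.2. By Tate duality, it remains to prove that
$$\mathrm{Ext}^1(\mathbf S,\mathbf S)\to\mathrm{Ext}^1(\mathbf S,\mathcal R(\delta_2))\to\mathrm{Ext}^1(\mathbf S,\mathcal R(\delta_3\chi))$$
is surjective. The cokernel of the first map lies in the dual of $\mathrm{Hom}(\mathcal R(\delta_1),\mathbf S(\chi))$, which vanishes because $N\ne0$. The second map is bijective, because the torsion module $\mathcal R(\delta_3\chi)/\mathcal R(\delta_2)$ has weights strictly between $h_3$ and $h_2$. ∎

## 5. Extension groups of principal series in families

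In this section $n=2$, and $\mathrm{Ext}^1_Z$ denotes extensions with a central character. Put $s\delta=(\delta_2,\delta_1)$ and $\theta=\delta_1\delta_2^{-1}\chi^{-1}$. We view $\mathrm{PS}(\delta)$ as the space of locally analytic $f:\mathbf Q_p\to A$ with
$$\theta(x)^{-1}f(x)=\sum_{j\ge0}\partial_j(f)x^{-j}\quad\text{near }\infty.$$
The elements $\sigma=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $[a]=\mathrm{diag}(a,1)$ act by $\sigma f(x)=f(x+1)$ and $[a]f(x)=\delta_1(a)f(x/a)$.

### 5.1 A complex

The form $\partial_0$ exhibits $\mathrm{PS}(\eta)$ as an induction from $B$. Let $V$ be a family with the same central character, and put $X=\mathrm{Hom}^{\rm cont}_A(V,A)\otimes\eta_2\chi$. Frobenius reciprocity gives
$$\mathrm{Ext}^1_Z(V,\mathrm{PS}(\eta))=H^1(\mathbf Q_p\rtimes\mathbf Q_p^\times,X).$$
Continuous cocycles suffice here, since a continuous extension of locally analytic Banach representations of a compact $p$-adic group is locally analytic.

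For $a\in\mathbf Z_p\setminus\{0\}$, the pairs $\Phi_a=\big([a]^{-1},\,[a]^{-1}\frac{\sigma^a-1}{\sigma-1}\big)$ are commuting endomorphisms of the complex $[X\xrightarrow{\sigma-1}X]$. Fix a topological generator $\gamma$ of $\mathbf Z_p^\times$. Let $C(V,\eta)$ be the Koszul complex of $\Phi_\gamma-1$ and $\Phi_p-1$ on this two-term complex. It is exact in $V$ and commutes with specialization. Its $H^1$ is the group above, because $\mathbf Q_p\rtimes\mathbf Q_p^\times$ is the ascending HNN extension of $\mathbf Z_p\rtimes\mathbf Z_p^\times$ by $[p]$.

For a character $\lambda$, let $K(\lambda)$ be the Koszul complex of $\lambda(\gamma)-1$ and $\lambda(p)-1$ on $A$. It is acyclic if $\lambda$ is non-trivial at every point.

**Lemma 5.1.** *Up to acyclic pieces, $C(\mathrm{PS}(\delta),\eta)$ is filtered by $K(\delta_1/\eta_2)[-1]$ and by $K(z^j\delta_2/\eta_2)$ and $K(z^{j+1}\delta_2/\eta_2)[-1]$ for $0\le j\le j_0$, where $j_0$ is large.*

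*Proof.* The module $X$ is an extension of the distributions on $\mathbf Q_p$ by the distributions supported at $\infty$.

On the former, $\sigma-1$ is injective. Its cokernel is the module of functions $m(c)=\mu(c+\mathbf Z_p)$ on $\mathbf Q_p/\mathbf Z_p$, and $(\Phi_pm)(c)$ is a constant times $m(pc)$. So $\Phi_p-1$ is invertible on $\{m(0)=0\}$. On the quotient $A$, the operator $\Phi_a$ acts by $(\delta_1/\eta_2)(a)$.

On the latter, $[a]^{-1}\partial_j=(\delta_2/\eta_2)(a)a^j\partial_j$, and $\sigma$ acts unipotently on the span of $\partial_0,\dots,\partial_j$. This gives the other pieces. Modulo $\partial_0,\dots,\partial_{j_0}$, the operator $\Phi_p$ has norm $<1$ for the norms dual to all small discs around $\infty$. So $\Phi_p-1$ is invertible there. ∎

Consider an extension of $\mathrm{PS}(\delta)$, or of $\mathrm{PS}^{\rm alg}(\delta)$, by $\mathrm{PS}(s\delta)$. Lift $\mathbf 1=1_{\mathbf Z_p}$ to $\tilde f$ and put
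$$\mathbb T=\partial_0\big((\sigma-1)\tilde f\big)\in A.$$
This does not depend on the lift.

**Corollary 5.2.** *Assume that $\delta_1/\delta_2\notin z^{\mathbf Z}$ at every point.*

1. *$\mathbb T:\mathrm{Ext}^1_Z(\mathrm{PS}(\delta),\mathrm{PS}(s\delta))\to A$ is bijective.*
2. *$\mathrm{Ext}^1_Z(\mathrm{PS}(\delta),\mathrm{PS}(\delta))=\{\zeta(\psi,-\psi)\}\cong\mathrm{Hom}(\mathbf Q_p^\times,A)$, and $H^2C(\mathrm{PS}(\delta),\delta)\cong A$ compatibly with specialization.*
3. *If $\delta_j=\mathrm{unr}(\phi_j)z^{h_j}$ with $h=h_1-h_2>0$, both $\mathrm{Ext}^1_Z$ groups are unchanged when the source is restricted to $\mathrm{PS}^{\rm alg}(\delta)$.*

*Proof.* In (1) and (2), only one piece of Lemma 5.1 survives. For (3), the operator $(d/dx)^h$ identifies $\mathrm{PS}(\delta)/\mathrm{PS}^{\rm alg}(\delta)$ with $\mathrm{PS}(\delta_1z^{-h},\delta_2z^h)$. For this source no piece survives. ∎

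Let $0\to\mathrm{PS}(\delta)\to Y(\delta)\to\mathrm{PS}(s\delta)\to0$ be the extension with $\mathbb T=1$. For an extension of $\mathrm{PS}(\delta)$ or $\mathrm{PS}^{\rm alg}(\delta)$ by $Y(\delta)$, we write $\mathbb T$ for the invariant of its push-forward to $\mathrm{PS}(s\delta)$. By Corollary 5.2, such an extension with a central character and $\mathbb T=0$ is some $\zeta(\psi,-\psi)$.

### 5.2 Locally algebraic points

Let $\delta$ be as in Corollary 5.2(3), so that $\phi_1\ne\phi_2$. Let $\delta'$ be obtained by exchanging $\phi_1$ and $\phi_2$, and put $k=h-1$. Let $J:\mathrm{PS}^{\rm alg}(\delta')\to\mathrm{PS}^{\rm alg}(\delta)$ be the standard intertwining operator, so that
$$\partial_0(Jf)=\frac1{k!}\int f^{(k)}(x)\,dx$$
for $f$ of compact support. Define $J'$ symmetrically. Then $JJ'=\pm\mu(\phi_1/\phi_2)$, where $\mu$ is a non-zero rational function independent of the weights. Put $\psi'=(\log,-\log)$.

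**Lemma 5.3.** *(1) There is a map $j:\mathrm{PS}(\delta')\to Y(\delta)$ which restricts to $k!\,J$ and induces $(d/dx)^h:\mathrm{PS}(\delta')\to\mathrm{PS}(s\delta)$.*

*(2) The class $j_*J'^*\zeta(\psi')\in\mathrm{Ext}^1_Z(\mathrm{PS}^{\rm alg}(\delta),Y(\delta))$ has $\mathbb T=\pm2\,h!$.*

*Proof.* (1) Push out $0\to\mathrm{PS}^{\rm alg}(\delta')\to\mathrm{PS}(\delta')\to\mathrm{PS}(s\delta)\to0$ along $k!\,J$. A lift of $1_{\mathbf Z_p}$ is $\tilde f=x^h1_{\mathbf Z_p}/h!$. The leading term of $(\sigma-1)\tilde f$ is $x^k1_{\mathbf Z_p}/k!$. So the push-out has $\mathbb T=1$, and it is $Y(\delta)$.

(2) Near $\infty$, the function $J'(x^k1_{\mathbf Z_p})$ is $\theta'(x)$ times a polynomial in $1/x$ of degree $\le k$ with constant term $1$. Differentiating $k$ times gives $J'(1_{\mathbf Z_p})=\theta'(x)x^{-k}$ near $\infty$, a locally constant function. Lift it by $\theta'(x)x^{-k}(1+2\epsilon\log x)$ near $\infty$. Applying $\sigma-1$ gives $2\epsilon\,\theta'(x)x^{-k}\log(1+1/x)$. The $h$-th derivative of its coefficient of $\epsilon$ has leading term $\pm2\,h!\,\theta'(x)x^{-2h}$. ∎

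Suppose in addition that $\phi_1/\phi_2\ne p^{\pm1}$. Then $J$ is bijective. So $Y(\delta)$ and $Y(\delta')$ are both the amalgam of $\mathrm{PS}(\delta)$ and $\mathrm{PS}(\delta')$ along their locally algebraic vectors, and $j$ extends to an isomorphism $Y(\delta')\cong Y(\delta)$. The self-extension $Y(\delta'(1+\epsilon\psi'))$ therefore gives a class $e'\in\mathrm{Ext}^1_Z(\mathrm{PS}(\delta),Y(\delta))$. Since $(k!\,J)^{-1}=\pm J'/k!\,\mu$, we get
$$\mathbb T(e')=\pm\frac{2h}{\mu(\phi_1/\phi_2)}.\tag{5.1}$$

## 6. Locally analytic representations for the semistable case

### 6.1 A family through a Steinberg module

Let $\mathbf S$ be non-critical Steinberg of rank two, with parameter $\delta=(\delta_1,\delta_2)$ and weight gap $h$. The choices in §§6.1–6.2 are made once for each isomorphism class of $\mathbf S$.

Let $\psi_{\mathbf S}\in\mathscr L(\mathbf S)$ have weight $1$. Let $A$ be the ring of a small closed disc with coordinate $\kappa$, which we shrink freely. Put
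$$\delta_A=(\delta_1\exp(\kappa\psi_{\mathbf S}),\delta_2),\qquad\eta=\delta_{A,1}/\delta_{A,2}.$$
The complex $R\Gamma(\mathcal R_A(\eta))$ is $[A^2\to A]$ in degrees $1,2$. The differential vanishes at $0$, and its derivative there is cup product with $\psi_{\mathbf S}$. So in a suitable basis it is $(0,\kappa)$. Hence $H^1$ is free of rank one, generated by a class $\mathbf x$ lifting the class of $\mathbf S$.

Let $\mathbf S_A$ be the corresponding extension. By Lemma 4.1 we can fix $\tau_A\in H^1(\mathrm{End}\,\mathbf S_A)$ whose lower left entry $\mathbf y$ generates $H^1(\mathcal R_A(\eta^{-1}))\cong A$. Its value $\tau_{\mathbf S}$ at $0$ spans a complement to the trianguline deformations of $\mathbf S$.

Let $y_m$ be the point $\kappa=(p-1)p^m$, for large $m$. There $\mathbf S_A$ is generic crystalline and non-split, with weight gap $h_m=h+(p-1)p^m$. Both of its refinements are non-critical.

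Put $Y=Y(\delta_A)$ and $Y_0=Y/\kappa Y$. Let $K=j(\mathrm{PS}(\delta'))\subset Y_0$. At $\kappa=0$ the image of $J$ is the finite-dimensional constituent of $\mathrm{PS}(\delta)$. So $K$ has no Steinberg constituent.

**Proposition 6.1.** *There is a class $e\in\mathrm{Ext}^1_Z(\mathrm{PS}(\delta_A),Y)$ with $\mathbb T(e)=1$ whose image in $\mathrm{Ext}^1(\mathrm{PS}^{\rm alg}(\delta),Y_0/K)$ is zero.*

*Proof.* A class with $\mathbb T=1$ is obtained by extending the class of $Y$ from $\mathrm{PS}(s\delta_A)$ to $Y(s\delta_A)$. The obstruction lies in $H^2C(\mathrm{PS}(\delta_A),\delta_A)=A$. It vanishes at every $y_m$ by (5.1), so it is zero.

By Lemma 5.3(2), the resulting class at $\kappa=0$, restricted to $\mathrm{PS}^{\rm alg}(\delta)$, is a multiple of $j_*J'^*\zeta(\psi')$ plus some $\zeta(\psi_0)$. Subtract $\zeta(\psi_0)$. ∎

At $y_m$, let $\tau'_m$ be the deformation which is trianguline for the second refinement, with parameter $\psi'$. By (4.2) it is not trianguline for the first. So we can write $\tau_A(y_m)=\tau_m+c_m\tau'_m$ with $\tau_m$ trianguline for the first refinement. Define $\psi_m$ and $a_m$ by
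$$\zeta(\psi(\tau_m))+c_me'=\zeta(\psi_m)+a_m\,e(y_m).\tag{6.1}$$

**Proposition 6.2.** *If $a\in\mathrm{Frac}(A)$ satisfies $a(y_m)=a_m$ for all large $m$, then $a$ has a simple pole at $0$.*

*Proof.* Write the Hodge line at $y_m$ as $e_2+\ell e_1$, in the Frobenius eigenbasis given by the standard bases of the two graded pieces. Then $\mathbf x(y_m)=\pm\exp(\ell)$. By (4.2), the lower left entry of $\nu(\tau'_m)$ is $\pm2/\ell$. So $c_m=\pm\ell\exp^*(\mathbf y(y_m))/2$, and (5.1) gives
$$a_m=\pm\,h_m\,\mu(\alpha_m)^{-1}\,\ell\,\exp^*(\mathbf y(y_m)),\qquad\text{where }\eta(y_m)=z^{h_m}\mathrm{unr}(\alpha_m).$$

We use Nakamura's rank one $\varepsilon$-isomorphism [Na]. For a character $\lambda$ over $A$, it gives a basis of $\det R\Gamma(\mathcal R_A(\lambda))$ with the following property. At a point where $\lambda=z^i\mathrm{unr}(\alpha)$ with $\alpha\ne1,p^{-1}$, the induced basis $b$ of $H^1$ satisfies $b=\exp(c)$ if $i\ge1$, and $\exp^*b=c$ if $i\le0$. Here $c$ is, up to sign, a product of $\Gamma^*(i)$, $1-\alpha$ and $1-p^{-1}\alpha^{-1}$ with fixed exponents $\pm1$. As usual, $\Gamma^*(i)$ is $(i-1)!$ for $i\geq1$ and $\pm1/(-i)!$ for $i\le0$.

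For $\lambda=\eta^{-1}$ this basis is a unit of $A$ times $\mathbf y$. For $\lambda=\eta$, the complex has differential $(0,\kappa)$, so away from $0$ the basis is a unit times $\kappa\mathbf x$.

For large $m$, the valuations of
$$h_m,\quad h_m!,\quad(h_m-1)!,\quad1-\alpha_m^{\pm1},\quad1-p^{-1}\alpha_m^{\pm1},\quad\mu(\alpha_m)$$
are affine functions of $p^m$. This follows from Legendre's formula and from the constancy of $\mathrm{val}(\alpha_m)+h_m$. Since $\mathrm{val}(\kappa(y_m))=m$, we obtain
$$\mathrm{val}(a_m)=-m+C_0+C_1p^m.$$
On the other hand, $\mathrm{val}(a(y_m))=m\cdot\mathrm{ord}_0(a)+C$ for large $m$. Hence $\mathrm{ord}_0(a)=-1$. ∎

### 6.2 The representation $\widetilde W(\mathbf S)$

Call $\mathbf S$ *interpolable* if there are $\psi_A\in\mathrm{Hom}((\mathbf Q_p^\times)^2,A)$ and $a\in\kappa^{-1}A$ with values $\psi_m$ and $a_m$ at $y_m$ for all large $m$. They are then unique. This is a local condition. Theorem 7.5 shows that it holds for every $\mathbf S$ that occurs globally.

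Assume that $\mathbf S$ is interpolable. Let $Y^+\supset Y$ be $\kappa^{-1}$ times the preimage of $K$ in $Y$. Let $Q\subset\mathrm{PS}(\delta_A)$ be the preimage of $\mathrm{PS}^{\rm alg}(\delta)$.

Consider the extension with class $\kappa(\zeta(\psi_A)+ae)$. By Proposition 6.1, its reduction modulo $\kappa$ and $K$ splits over $\mathrm{PS}^{\rm alg}(\delta)$. Let $\Lambda$ be the preimage of the image of a splitting. Identifying $\kappa Y^+$ with $Y^+$ by division by $\kappa$, we get
$$0\to Y^+\to\Lambda\to Q\to0.\tag{6.2}$$
After inverting $\kappa$, this extension has class $\zeta(\psi_A)+ae$.

Put $\widetilde W(\mathbf S)=\Lambda/\kappa\Lambda$, and let $W(\mathbf S)$ be the kernel of its projection onto $\mathrm{PS}^{\rm alg}(\delta)$. There is a natural map $\mathrm{PS}(\delta)\to Y^+/\kappa Y^+\subset W(\mathbf S)$, whose kernel and cokernel have no Steinberg constituent. We let $\epsilon$ act on $\Lambda$, and hence on $\widetilde W(\mathbf S)$, by $\Lambda\to Q\subset Y^+$.

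### 6.3 The representation $\pi(\mathbf D)$

Let $\mathbf D$ be generic and non-critical. Consider the pairs $(u,i)$ with $i\in S_0(u)$ such that the subquotient $\mathbf S$ in positions $i,i+1$ is interpolable.

Amalgamate along $P$ all the $\mathrm{PS}(\delta_u)$ and, for these pairs, all the $\mathrm{Ind}_iW(\mathbf S)$. Divide by the largest subrepresentation not having $\pi^{\rm alg}$ as a constituent. The result $\pi_1(\mathbf D)$ has socle $\pi^{\rm alg}$ and contains it exactly once.

Let $\mathcal T_{u,i}$ be the space of deformations of $\mathbf D$, together with its triangulation minus the $i$-th step, whose rank two graded piece is a multiple $c\,\tau_{\mathbf S}$. Let $\psi^\circ\in\mathrm{Hom}(T,E)$ record the other graded pieces, with $\psi^\circ_i=\psi^\circ_{i+1}=0$. Put
$$\mathcal T=\bigoplus_u\mathrm{Ext}^1_u(\mathbf D)\oplus\bigoplus_{(u,i)}\mathcal T_{u,i}.$$
Let $g_{\mathbf D}:\mathcal T\to H^1(\mathrm{End}\,\mathbf D)$ be the sum map. Define $\gamma_{\mathbf D}:\mathcal T\to\mathrm{Ext}^1_G(P,\pi_1(\mathbf D))$ on the two kinds of summands by
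$$\gamma_{\mathbf D}(\tau)=\zeta(\psi(\tau)),\qquad\gamma_{\mathbf D}(\tau)=c\,[\mathrm{Ind}_i\widetilde W(\mathbf S)]\big|_P+\zeta(\psi^\circ).$$

Let $\widetilde\pi$ be the resulting extension of $P\otimes\mathcal T$ by $\pi_1(\mathbf D)$, and put
$$\pi'(\mathbf D)=\ker\big(\widetilde\pi\to\pi^{\rm alg}\otimes\mathcal T\xrightarrow{\,g_{\mathbf D}\,}\pi^{\rm alg}\otimes H^1(\mathrm{End}\,\mathbf D)\big).$$
Divide $\pi'(\mathbf D)$ by its largest subrepresentation not having $\pi^{\rm alg}$ as a constituent. The quotient has socle $\pi^{\rm alg}\oplus S$, where $S$ injects into the semisimple quotient $\pi^{\rm alg}\otimes\ker g_{\mathbf D}$. So $S$ has a complement containing $\pi_1(\mathbf D)$.

**Definition 6.3.** We denote this complement by $\pi(\mathbf D)$. It has finite length and socle $\pi^{\rm alg}$.

## 7. Local-global compatibility

### 7.1 Patched eigenvariety

We use the following facts from [CEG+] and [BHS1, §3]; see [Di1, §4.1] and [BD2, §3.1] for this version.

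There is a complete noetherian ring $R_\infty=R^p\widehat\otimes R^\square_{\bar r}$ acting on a unitary Banach representation $\Pi_\infty$ of $G$. The dual $M$ of $\Pi_\infty$ is finitely generated over $R_\infty[[\mathrm{GL}_n(\mathbf Z_p)]][1/p]$. For a point $y$ of the generic fibre $\mathfrak X_\infty=\mathfrak X^p\times\mathfrak X_{\bar r}$, put $\Pi_y=\Pi_\infty[\mathfrak m_y]$.

The Jacquet module defines a Cohen–Macaulay sheaf on $\mathfrak X_\infty\times\widehat T$. Its fibre at $(y,\delta)$ is dual to the eigenspace $J(y,\delta)\subset J_B(\Pi_y^{\rm an})$ for the character of $\mathbf 1\in\mathrm{PS}(\delta)$. Its schematic support $\mathcal E$ is reduced, and is a union of irreducible components of $\mathfrak X^p\times X_{\rm tri}(\bar r)$.

**Hypothesis 7.1.** The point $x=(x^p,\rho_p)$ is such that $x^p$ is smooth, $\rho_p$ is generic, non-critical and semistable with regular weights, and the locally algebraic vectors of $\Pi_x$ are a non-zero sum of copies of $\pi^{\rm alg}$.

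If $x$ is automorphic, the first and last conditions follow from classical local-global compatibility, and $\Pi_x$ is the Hecke eigenspace.

Call $(y,\delta)\in\mathcal E$ *good* if $y^p$ is smooth, $\delta$ is the parameter of a non-critical refinement, and either $y=x$ or $\rho_y$ is generic crystalline. The next lemma is standard; compare [Di1, §4] and [He, §7.2].

**Lemma 7.2.** *(1) At a good point, the completed local ring of $\mathcal E$ is the deformation ring of $y^p$ and of the triangulated representation $\rho_y$. It is smooth.*

*(2) At a good point, no non-locally algebraic constituent of $\mathrm{PS}(\delta)$ embeds in $\Pi_y$.*

*(3) Consider the principal series obtained from $\mathrm{PS}(\delta_u)$ by permuting the $\phi_j$ and the $h_j$. The only one of their constituents which embeds in $\Pi_x$ is $\pi^{\rm alg}$.*

*Proof.* By [OS] and [Br1], a non-locally algebraic constituent embedding in $\Pi_y$ gives a point $(\rho_y,\delta'')\in X_{\rm tri}(\bar r)$ of non-dominant weight. In case (2), it can be taken with the same ordering of eigenvalues as $\delta$.

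Take any point $(\rho_y,\delta'')$ obtained by permuting weights, and also eigenvalues if $y=x$. By semicontinuity, $\mathcal R(\delta''_1)$ maps non-trivially to $D_{\rm rig}(\rho_y)$. By non-criticality, $\delta''_1$ has weight $h_1$ and the image is saturated. The space of such maps is a line. Since $X_{\rm tri}(\bar r)$ is reduced and such maps exist at a dense set of points, the submodule extends to a neighbourhood. Pass to the quotient and repeat.

Thus $\delta''$ is dominant. This proves (2) and, with Hypothesis 7.1, also (3). It shows moreover that the local ring of $X_{\rm tri}(\bar r)$ is a quotient of the trianguline deformation ring. By Lemma 4.1, the latter is smooth of dimension $n^2+n(n+1)/2=\dim X_{\rm tri}(\bar r)$. This proves (1). ∎

### 7.2 Interpolation of homomorphisms

Let $V$ be a family over $A$. Suppose that $R_\infty$ acts continuously on $V$, commuting with $G$, and acts through a map $R_\infty\to A$ on the graded pieces. Put
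$$\mathcal M(V)=\big(M\otimes_{R_\infty[[\mathrm{Iw}]]}V\big)\big/\langle gm\otimes gv-m\otimes v:\ g\in G\rangle,$$
where $\mathrm{Iw}$ is the Iwahori subgroup. This functor is right exact and commutes with specialization.

**Lemma 7.3.** *The $A$-module $\mathcal M(V)$ is finitely generated. If $A$ is finite over $E$, its $E$-dual is $\mathrm{Hom}^{\rm cont}_{R_\infty[G]}(V,\Pi_\infty)$.*

*Proof.* For finiteness we may assume $V=\mathrm{PS}(\delta)$. For large $r$, let $\mathcal A_r$ be the Banach $A$-module of $r$-analytic functions supported on $\overline BN_0$. It is stable under $\mathrm{Iw}$, and its translates span $V$. So generators $m_1,\dots,m_d$ of $M$ give a surjection $\mathcal A_r^d\to\mathcal M(V)$.

Take a strictly contracting $t\in T$. Every $f\in\mathcal A_r$ can be written as $\sum_{n\in N_0/tN_0t^{-1}}nt\,f_n$, with $f_n\in\mathcal A_{r-1}$ depending continuously and linearly on $f$. Express each $(nt)^{-1}m_i$ in terms of the $m_j$. This gives an endomorphism $U$ of $\mathcal A_r^d$ which factors through $\mathcal A_{r-1}^d$ and induces the identity on $\mathcal M(V)$. It is compact, so $\mathrm{coker}(1-U)$ is finitely generated.

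If $A$ is finite over $E$, then $\mathcal M(V)$ is the cokernel of a continuous map from an LB space to $V^d$. Having finite codimension, the image is closed. So all linear forms on $\mathcal M(V)$ are continuous, which gives the last assertion. ∎

Let $t$ be a tangent vector to $\mathfrak X_\infty$ at $y$. Let $Q$ be $\mathrm{PS}(\delta)$ or $\mathrm{PS}^{\rm alg}(\delta)$, with a map $Q\to V$, and let $\widetilde V$ be an extension of $Q$ by $V$. Let $r\in R_\infty$ act on $\widetilde V$ by $r(y)+t(r)\epsilon$, where $\epsilon$ is the composite $\widetilde V\to Q\to V$.

Given $f:V\to\Pi_y$, we say that the class of $\widetilde V$ is *$f$-compatible with $t$* if $f$ extends to an $R_\infty[G]$-linear map $\widetilde V\to\Pi_\infty$. We say *compatible* if this holds for all $f$. By Baer sum, the $f$-compatible pairs (class, $t$) form a vector space.

**Proposition 7.4.** *Let $(y,\delta)$ be good.*

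1. *$\mathrm{Hom}_G(\mathrm{PS}(\delta),\Pi_y)=\mathrm{Hom}_G(\mathrm{PS}^{\rm alg}(\delta),\Pi_y)=J(y,\delta)$. For the universal character, $\mathcal M(\mathrm{PS})$ is locally free on $\mathcal E$ near $(y,\delta)$.*
2. *For $f\ne0$, the class $\zeta(\psi)$ is $f$-compatible with $t$ if and only if $t$ is trianguline with parameter $\psi$. This holds for either choice of $Q$.*
3. *Suppose that $\rho_y$ is crystalline and that its subquotient in positions $i,i+1$ is non-split. Put $\mathbf Y=\mathrm{Ind}_iY(\delta_i,\delta_{i+1})$. Then $\mathrm{Hom}_G(\mathbf Y,\Pi_y)=J(y,\delta)$, and $\mathcal M(\mathbf Y)$ is locally free near $(y,\delta)$.*

*Proof.* (1) The restriction maps are injective, by Lemma 7.2(2) and because $\mathbf 1$ generates $\mathrm{PS}^{\rm alg}(\delta)$. By Lemma 7.2(1), the Jacquet sheaf is locally free near $(y,\delta)$, say of rank $d$.

The nearby points with non-integral weight differences are Zariski dense. At these points, Emerton's adjunction theorem [Em] identifies maps from the principal series with Jacquet eigenvectors. So $\mathcal M(\mathrm{PS})$ has generic rank $d$. Its fibre at $(y,\delta)$ has dimension at most $d$. Both assertions follow.

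(2) If $t$ is trianguline with parameter $\psi$, specialize the locally free module of (1) at the corresponding $E[\epsilon]$-point of $\mathcal E$. Conversely, an extension of $f$ sends $E[\epsilon]\mathbf 1$ to a free $E[\epsilon]$-submodule of the Jacquet module. So $(t,\psi)$ is tangent to $\mathcal E$, and Lemma 7.2(1) applies.

(3) The refinement $\delta'$ obtained by exchanging $\phi_i$ and $\phi_{i+1}$ is non-critical, and $\mathrm{PS}^{\rm alg}(\delta')\cong\mathrm{PS}^{\rm alg}(\delta)$. So $(y,\delta')$ is good. By (1), a map from $\mathrm{PS}^{\rm alg}(\delta)$ to $\Pi_y$ extends uniquely to $\mathrm{PS}(\delta)$ and to $\mathrm{PS}(\delta')$. By Lemma 7.2(2), the two extensions agree on $\mathrm{Ind}_i\mathrm{PS}^{\rm alg}(\delta_i,\delta_{i+1})$. So they glue to $\mathbf Y$.

The same applies at nearby points of very regular algebraic weight. These are Zariski dense, because the weight map is smooth by Lemma 4.2. This gives local freeness. ∎

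### 7.3 Non-trianguline deformations

**Theorem 7.5.** *Assume Hypothesis 7.1. Let $i\in S_0(u)$, and let $\mathbf S$ be the subquotient of $\mathbf D$ in positions $i,i+1$.*

1. *$\mathbf S$ is interpolable.*
2. *Every map $P\to\Pi_x$ extends uniquely to $\mathrm{Ind}_iW(\mathbf S)$.*
3. *For $\tau\in\mathcal T_{u,i}$, the class $c\,[\mathrm{Ind}_i\widetilde W(\mathbf S)]|_P+\zeta(\psi^\circ)$ is compatible with every tangent vector lifting $\tau$.*

*Proof. Step 1: a curve.* By Lemma 4.2, extend $\mathbf S_A$ to a triangulated deformation $\mathbf D_A$ of $\mathbf D$ with weights $h_j+(i+1-j)\kappa$. Call its parameter $\boldsymbol\delta$. By Lemma 4.2 over $A[\epsilon]$, extend $\tau_A$ to a first order deformation of $\mathbf D_A$, whose other graded pieces are given by some $\psi^\circ_A$.

By [KL] and [KPX], after shrinking the disc these come from Galois representations. Keeping $x^p$ fixed, we obtain a map $R_\infty\to A$ and a derivation $t:R_\infty\to A$. The parameter $\boldsymbol\delta$ is regular, in the sense of [BHS1], outside finitely many points. So the disc maps to $X_{\rm tri}(\bar r)$, and by Lemma 7.2(1) it maps to $\mathcal E$.

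The points $y_m$ satisfy the assumptions of Proposition 7.4(3). Let $d$ be the rank of $\mathcal M(\mathrm{PS}(\boldsymbol\delta))$, and put $\mathbf Y=\mathrm{Ind}_iY$.

*Step 2: crystalline points.* We claim that exactly one class of the form $\zeta(\psi)+a\,\mathrm{Ind}_i(e)$ is compatible with $t(y_m)$, namely the one with $(\psi,a)=(\psi_m+\psi^\circ_A(y_m),a_m)$.

Choose a tangent vector $t'$ which is trianguline for $\delta'$, with parameter $\psi'$ in positions $i,i+1$ and $0$ elsewhere. By local freeness of $\mathcal M(\mathbf Y)$ at $(y_m,\delta')$, the class $\mathrm{Ind}_i(e')$ is compatible with $t'$. The vector $t(y_m)-c_mt'$ is trianguline for $\boldsymbol\delta(y_m)$. So existence follows from Proposition 7.4(2) and (6.1).

For uniqueness, suppose that $\zeta(\psi)+c\,\mathrm{Ind}_i(e')$ is compatible with $0$. Choose $t_1$ trianguline with parameter $\psi$. By Proposition 7.4(2), $-t_1$ is trianguline for $\delta'$ with parameter $c\psi'$. On the rank two subquotient, $\nu(t_1)$ then preserves three distinct lines, so it is scalar. By (4.2), $c=0$. Then $\psi=0$ by Proposition 7.4(2).

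*Step 3: meromorphy.* Treat the coordinates of $(\psi,a)$ as polynomial variables over $A$. Form the extension of $\mathrm{PS}(\boldsymbol\delta)$ by $\mathbf Y$ with class $\zeta(\psi)+a\,\mathrm{Ind}_i(e)$, with $R_\infty$ acting through $t$. By Lemma 7.3 and right exactness, $\mathcal M$ of it is finitely generated over $A[\psi,a]$. So the locus where its fibre has dimension at least $2d$ is closed.

Above $y_m$, this locus is the set of compatible classes, which is one point. The $y_m$ are dense in $\mathrm{Spec}\,A$. So the generic fibre of the locus is a single rational point, and it specializes to these points for large $m$.

Thus $(\psi_m,a_m)$ is interpolated by meromorphic $(\psi_A,a)$. By Proposition 6.2, $a\in\kappa^{-1}A$. Put $\mathbf c=\zeta(\psi_A+\psi_A^\circ)+a\,\mathrm{Ind}_i(e)$. Since the generic fibre has dimension $2d$, every linear form $\mathcal M(\mathrm{PS}(\boldsymbol\delta))\to\mathrm{Frac}(A)$ extends to $\mathcal M$ of the extension with class $\mathbf c$.

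*Step 4: specialization.* Let $b\ge0$. Let $0\to\mathcal V\to\widetilde{\mathcal V}\to\mathcal Q\to0$ be a lattice in the extension with class $\kappa^b\mathbf c$, on which $R_\infty$ acts through $\kappa^bt$. Assume that $(\mathcal V,\mathcal Q)$ is $(\mathbf Y,\mathrm{PS}(\boldsymbol\delta))$ or $(\mathrm{Ind}_iY^+,\mathrm{Ind}_iQ)$. We claim that every $f:\mathrm{PS}(\delta_u)\to\Pi_x$ extends to an $R_\infty[G]$-linear map $\widetilde{\mathcal V}/\kappa\to\Pi_\infty$.

By Proposition 7.4(1), lift $f$ to an invariant pairing $M\times\mathrm{PS}(\boldsymbol\delta)\to A_{(\kappa)}$. By Step 3 it extends to a pairing $\beta$ on $M\times\widetilde{\mathcal V}$, with poles of bounded order at $0$.

If $\beta$ had a pole on $\mathcal V$, its leading term would be a non-zero map $\mathcal V/(\kappa\mathcal V+\mathrm{PS}(\boldsymbol\delta))\to\Pi_x$. The source does not have $\pi^{\rm alg}$ as a constituent, so this contradicts Lemma 7.2(3).

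If $\beta$ has a pole on $\widetilde{\mathcal V}$, its leading term is a map $\mathcal Q/\kappa\to\Pi_x$. By Lemma 7.2(3) it factors through the image of $\mathcal Q$ in $\mathrm{PS}(\delta_u)$. This image contains $P$, so by Proposition 7.4(1) and Lemma 7.2(2) the map extends to $\mathrm{PS}(\delta_u)$. It therefore lifts to an integral pairing on $M\times\mathcal Q$. Subtracting a multiple of this pairing lowers the order of the pole and does not change $\beta$ on $\mathcal V$.

So $\beta$ can be taken integral, and its reduction is the required map. All the maps used here are continuous, by Lemma 7.3 applied modulo powers of $\kappa$.

*Step 5: conclusion.* Suppose that $\psi_A$ has a pole of order $b>0$. Apply Step 4 to the integral class $\kappa^b\mathbf c$, with $f\neq0$. The tangent vector at $0$ is zero. The map on $\mathbf Y/\kappa$ kills $\mathrm{Ind}_iK$, by Lemma 7.2(3). So by Proposition 6.1, the class $\zeta((\kappa^b\psi_A)(0))$ is $f$-compatible with $0$. This contradicts Proposition 7.4(2), and (1) follows.

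Now apply Step 4, with $b=0$, to the lattice induced from (6.2). Here the other characters are deformed by $\psi^\circ_A$, using the endomorphism $\epsilon$ of $\Lambda$. Since $\epsilon$ kills $W(\mathbf S)$, we get the existence in (2). Uniqueness follows from Lemma 7.2(3).

We also get (3) for the vector $t(0)$, which has $c=1$. Any other tangent vector in (3) is $c\,t(0)$ plus a trianguline vector. So (3) follows from Proposition 7.4(2). ∎

### 7.4 Main theorem

*Proof of Theorem 1.2(1).* Let $f:\pi^{\rm alg}\hookrightarrow\Pi_x$. By Proposition 7.4(1), Theorem 7.5(2) and Lemma 7.2(3), it extends uniquely to $\pi_1(\mathbf D)$.

Choose a linear lift $t$ of $H^1(\mathrm{End}\,\mathbf D)$ to the tangent space at $x$. By Proposition 7.4(2) and Theorem 7.5(3), the class $\gamma_{\mathbf D}(\tau)$ is compatible with $t(g_{\mathbf D}(\tau))$ for every $\tau\in\mathcal T$.

So $f$ extends to a map $\widetilde\pi\to\Pi_\infty$, and $\mathfrak m_x$ kills the image of $\pi'(\mathbf D)$. By Lemma 7.2(3) we obtain a map $\pi(\mathbf D)\to\Pi_x$. It is injective because it is injective on the socle. ∎

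For the converse, fix $f:\pi^{\rm alg}\hookrightarrow\Pi_x$. Say that an extension of $P$ by one of the representations above *dies on $P_0$* if $f$ extends, with values in $\Pi_x$, to the preimage of $P_0$. Such classes form a vector space. It contains every class that is $f$-compatible with some tangent vector.

**Lemma 7.6.** *If $\psi$ is smooth and $\zeta(\psi)$ dies on $P_0$, then $\psi$ is constant on segments. For arbitrary $\psi$, the class $\zeta(\psi)$ dies on $P_0$ if and only if $\psi\in\psi(\mathrm{Ext}^1_u(\mathbf D))$.*

*Proof.* For smooth $\psi$ we may use intertwining operators to assume that each segment is consecutive in $u$. The class comes from a locally algebraic self-extension of $P$. By Hypothesis 7.1, the map $P\to\pi^{\rm alg}$ extends to the preimage of $P_0$ in it. Dividing by the kernel gives a locally algebraic self-extension of $\pi^{\rm alg}$, whose Jacquet module contains $E[\epsilon]\mathbf 1$ as a free module.

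Let $i\in S_0(u)$, and pass to the Iwahori invariants of the smooth factor. Exchanging positions $i,i+1$ does not give an exponent of $\pi^{\rm alg}$. So the Hecke operator $T_i$ preserves the generalized eigenspace for $u$. It is semisimple with sole eigenvalue $-1$ there, so it equals $-1$. The Bernstein relation then gives $\psi_i=\psi_{i+1}$.

The second assertion follows from the first, together with (4.1) and Proposition 7.4(2). ∎

*Proof of Theorem 1.2(2).* The socle of $\pi(\mathbf D')$ shows that $\mathbf D'$ has the same weights and the same $(\varphi,N)$-module as $\mathbf D$. The embedding gives a map $\pi'(\mathbf D')\to\Pi_x$ whose restriction $f$ to $\pi^{\rm alg}$ is non-zero. Hence every $\gamma_{\mathbf D'}(\tau')$ dies on $P_0$. Moreover, $\gamma_{\mathbf D'}(\tau')$ is $f$-compatible with $0$ when $g_{\mathbf D'}(\tau')=0$. We verify the hypotheses of Theorem 1.1.

*Rank two.* By Lemma 7.6, for every $u$,
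$$\psi(\mathrm{Ext}^1_u(\mathbf D'))\subset\psi(\mathrm{Ext}^1_u(\mathbf D)).\tag{7.1}$$
By (4.3), $\mathbf D$ and $\mathbf D'$ have the same Steinberg subquotients of rank two. In particular, all those of $\mathbf D'$ are interpolable.

*Rank three.* Let $i,i+1\in S_0(u)$, and let $\mathbf S$ be the common subquotient in positions $i,i+1$. Let $\omega,\omega'$ be the forms of Lemma 4.3 for the subquotients of $\mathbf D,\mathbf D'$ in positions $i,i+1,i+2$.

By Lemma 4.2, there are elements of $\mathcal T_{u,i}$ for $\mathbf D$ and for $\mathbf D'$ with $c=1$ and with smooth $\psi^\circ$ and $\psi'^\circ$. Both classes die on $P_0$, the first by Theorem 7.5(3). Their difference is $\zeta(\psi^\circ-\psi'^\circ)$. By Lemma 7.6, $\psi^\circ_{i+2}=\psi'^\circ_{i+2}$. So $\omega$ and $\omega'$ both kill $\tau_{\mathbf S}-\psi^\circ_{i+2}$.

By (7.1) and (4.1), they also both kill a trianguline deformation of $\mathbf S$ with any prescribed pair of weights. Indeed, two deformations of $\mathbf S$ with the same parameter differ by a deformation of the Hodge filtration alone. Such a deformation lifts to rank three with $\delta_3$ constant, so both forms kill it.

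These elements span $H^1(\mathrm{End}\,\mathbf S)$ modulo $\mathrm{val}$. Hence $\ker\omega=\ker\omega'$, and the two subquotients are isomorphic by Lemma 4.3.

*Projectors.* By (4.1) and (4.2), a linear relation among the $\mathrm{pr}'_I$ can be written as $\sum_u\nu(\tau'_u)=0$ with $\tau'_u\in\mathrm{Ext}^1_u(\mathbf D')$. Then $\sum\tau'_u$ is de Rham. Subtracting it from one term, which changes no weight, we may assume $\sum\tau'_u=0$. So $\sum\zeta(\psi(\tau'_u))$ is $f$-compatible with $0$.

By (7.1), choose $\tau_u\in\mathrm{Ext}^1_u(\mathbf D)$ with the same parameters. The same class is then $f$-compatible with a lift $t$ of $\sum\tau_u$. Hence the zero class is $f$-compatible with $t$. By Proposition 7.4(2), $t$ is trianguline with parameter $0$, so $\sum\nu(\tau_u)=0$. By (4.2), this is the given relation for the $\mathrm{pr}_I$.

Theorem 1.1 now gives $\mathbf D'\sim\mathbf D$. ∎

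## References

[BC] J. Bergdall, P. Chojecki, *An adjunction formula for the Emerton–Jacquet functor*, arXiv:1506.02151.

[Br1] C. Breuil, *Vers le socle localement analytique pour $\mathrm{GL}_n$*, I, Ann. Inst. Fourier 66 (2016); II, Math. Ann. 361 (2015).

[Br2] C. Breuil, *$\mathrm{Ext}^1$ localement analytique et compatibilité local-global*, Amer. J. Math. 141 (2019).

[BD1] C. Breuil, Y. Ding, *Higher $\mathcal L$-invariants for $\mathrm{GL}_3(\mathbb Q_p)$ and local-global compatibility*, arXiv:1803.10498.

[BD2] C. Breuil, Y. Ding, *Hodge filtration and crystalline representations of $\mathrm{GL}_n$*, arXiv:2512.12153.

[BHS1] C. Breuil, E. Hellmann, B. Schraen, *Une interprétation modulaire de la variété trianguline*, Math. Ann. 367 (2017).

[BHS2] C. Breuil, E. Hellmann, B. Schraen, *A local model for the trianguline variety and applications*, Publ. Math. IHÉS 130 (2019).

[BH] C. Breuil, F. Herzig, *Towards the finite slope part for $\mathrm{GL}_n$*, IMRN (2020).

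[CEG+] A. Caraiani, M. Emerton, T. Gee, D. Geraghty, V. Paškūnas, S. W. Shin, *Patching and the $p$-adic local Langlands correspondence*, Camb. J. Math. 4 (2016).

[Co] P. Colmez, *La série principale unitaire de $\mathrm{GL}_2(\mathbf Q_p)$: vecteurs localement analytiques*, in Automorphic Forms and Galois Representations, vol. 1, Cambridge, 2014.

[Di1] Y. Ding, *Simple $\mathcal L$-invariants for $\mathrm{GL}_n$*, arXiv:1807.10862.

[Di2] Y. Ding, *$p$-adic Hodge parameters in the crystabelline representations of $\mathrm{GL}_n$*, Publ. Math. IHÉS (2025).

[Em] M. Emerton, *Jacquet modules of locally analytic representations of $p$-adic reductive groups II*, preprint.

[FG] V. Fock, A. Goncharov, *Moduli spaces of local systems and higher Teichmüller theory*, Publ. Math. IHÉS 103 (2006).

[GRJ] I. Gaisin, J. Rodrigues Jacinto, *Arithmetic families of $(\varphi,\Gamma)$-modules and locally analytic representations of $\mathrm{GL}_2(\mathbf Q_p)$*, Doc. Math. 23 (2018).

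[GR] L. Gehrmann, G. Rosso, *Big principal series, $p$-adic families and $\mathcal L$-invariants*, Compos. Math. 158 (2022).

[GS] R. Greenberg, G. Stevens, *$p$-adic $L$-functions and $p$-adic periods of modular forms*, Invent. Math. 111 (1993).

[He] Y. He, *Towards the $p$-adic Hodge parameters in semistable representations of $\mathrm{GL}_n(\mathbf Q_p)$*, arXiv:2604.01846.

[KL] K. Kedlaya, R. Liu, *On families of $\varphi,\Gamma$-modules*, Algebra Number Theory 4 (2010).

[KPX] K. Kedlaya, J. Pottharst, L. Xiao, *Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules*, J. Amer. Math. Soc. 27 (2014).

[Na] K. Nakamura, *A generalization of Kato's local $\varepsilon$-conjecture to $(\varphi,\Gamma)$-modules over the Robba ring*, Algebra Number Theory 11 (2017).

[OS] S. Orlik, M. Strauch, *On Jordan–Hölder series of some locally analytic representations*, J. Amer. Math. Soc. 28 (2015).

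[Qi] Z. Qian, *On $\mathrm{Ext}^\bullet$ between locally analytic generalized Steinberg with applications*, arXiv:2512.24279.
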